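# The Calabi–Yau property holds in every Riemannian manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every conformal minimal immersion of a compact bordered Riemann surface into a smooth Riemannian manifold of dimension at least 3 is a uniform limit of complete ones bounded by Jordan curves. The same holds for arbitrary prescribed mean curvature. In particular, an open hemisphere of $S^3$ contains complete minimal surfaces, which answers a question of Choe. Every bordered Riemann surface also admits a complete proper conformal minimal immersion into every Cartan–Hadamard manifold of dimension at least 3.

## 1. Introduction

Throughout, $(N,g)$ is a smooth Riemannian manifold of dimension $n\ge3$, and $M$ is a compact connected Riemann surface with smooth nonempty boundary $bM$ and interior $M^\circ$.

### Known results

Nadirashvili [N] constructed a complete bounded minimal disc in $\mathbb R^3$. Alarcón, Drinovec Drnovšek, Forstnerič and López [ADFL] proved that every conformal minimal immersion $M\to\mathbb R^n$ is a uniform limit of complete ones bounded by Jordan curves. They also constructed complete proper examples in convex domains. Equivariant versions appear in [AF2].

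This kind of approximation is called the *Calabi–Yau property* (see [AFL, §6]). Forstnerič conjectured that it holds for minimal surfaces in every Riemannian manifold of dimension at least 3; see [F3].

In curved spaces, the known results of this type rely on special holomorphic representations. They cover complete bounded surfaces of mean curvature one in $\mathbb H^3$ [MUY, AF1], superminimal surfaces in self-dual Einstein four-manifolds [F1], and proper superminimal surfaces in $\mathbb H^4$ [F2].

Even the case of the round $S^3$ has remained open. Choe [Ch] asked whether a complete minimal surface can be immersed in an open hemisphere. Recent work of Bessa and Pessoa [BP] on this *Calabi–Choe problem* gives an obstruction: if such a surface is stochastically complete, its limit set contains the whole equator.

### New results

Let $\mathbf H$ assign smoothly to each oriented 2-plane $\Pi\subset T_qN$ a vector $\mathbf H(\Pi)\perp\Pi$. An **$\mathbf H$-immersion** is a smooth conformal immersion whose mean curvature vector is $\mathbf H$ of its tangent plane. On $M$, smooth means smooth up to the boundary. Minimal surfaces are the case $\mathbf H=0$, and constant mean curvature surfaces in oriented 3-manifolds are another case.

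**Theorem A.** Every $\mathbf H$-immersion $M\to N$ is a uniform limit of continuous maps $\tilde u:M\to N$ such that $\tilde u|_{M^\circ}$ is a complete $\mathbf H$-immersion and $\tilde u|_{bM}$ is injective. If $n\ge5$, the maps $\tilde u$ can be chosen injective on $M$.

**Corollary B.** For every $M$, every $\mathbf H$ and every nonempty open set $U\subset N$, there is a complete $\mathbf H$-immersion $M^\circ\to U$ with relatively compact image, bounded by Jordan curves.

In particular, Choe's question has an affirmative answer, in every bordered conformal type.

**Theorem C.** Suppose $N$ is connected and has a smooth proper function $\rho:N\to[0,c)$, $0<c\le\infty$, with positive definite Hessian. Then for every $M$ there is a complete proper conformal minimal immersion $M^\circ\to N$. It can be chosen to be an embedding if $n\ge5$.

Theorem C applies to $\mathbb H^3$, to all Cartan–Hadamard manifolds, and to open hemispheres. Embeddedness cannot be required in Theorem A when $n=3$, by [CM].

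### The idea

Brander and Dorfmeister [BD] keep the Weierstrass data of a Euclidean minimal surface fixed and switch on the mean curvature. A gauge factor, supplied by a loop group decomposition, absorbs the change. For example, Enneper's surface of order $k$ becomes a Smyth surface.

Like them, we treat curvature as a perturbation of Euclidean Weierstrass data, with ambient curvature switched on as well. We insert the Weierstrass data of a high-order Enneper surface along $bM$, keep these data fixed, and solve for a complex orthogonal gauge factor. This factor solves a $\bar\partial$-equation, and its role resembles that of their loop group factor. The main point is that the permitted size of the inserted piece depends only on the ambient geometry, and not on the surface being modified.

In flat space the insertion is essentially the Riemann–Hilbert modification of [AF1, ADFL]. The iteration uses Nadirashvili's Pythagorean argument.

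## 2. The gauge equations

We extend $g$ to a complex bilinear form $\langle\ ,\ \rangle$ and write $|\cdot|$ for the Hermitian norm. Put $(X\wedge Y)Z=\langle Y,Z\rangle X-\langle X,Z\rangle Y$.

A nonzero null vector $\psi$ determines the oriented plane with basis $(\operatorname{Re}\psi,-\operatorname{Im}\psi)$. Set
$$S(\psi)=\mathbf H(\psi)\wedge\bar\psi,\qquad\text{so that}\qquad S(\psi)\psi=|\psi|^2\mathbf H(\psi).$$
In a holomorphic coordinate $w$, a map $u$ is an $\mathbf H$-immersion exactly when $u_w$ is nonzero and null and $\nabla_{\bar w}u_w=S(u_w)u_w$. We identify $(1,0)$- and $(0,1)$-forms with their coefficients. If $\psi$ is a $(1,0)$-form, then $S(\psi)$ is a $(0,1)$-form.

Fix an $\mathbf H$-immersion $u:M\to N$ and a compact set $K\supset u(M)$. Write
$$V=u^*TN,\qquad \mathfrak g=\mathfrak{so}(V)\otimes\mathbb C,\qquad \varphi=\partial u .$$

**Constants.** The symbols $C_0,r_0,\varepsilon_0$ denote positive constants depending only on $(N,g,\mathbf H,K)$. Constants $C$ may also depend on $u$ and on other fixed choices, but never on the frequency $k$ introduced below. Both $C_0$ and $C$ may increase from line to line.

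For a small section $v$ of $V$, let $\tilde u=\exp_uv$, and let $\tau:V\to\tilde u^*TN$ be parallel transport along the defining geodesics. Then
$$\tau^{-1}d\tilde u=a(v)\nabla v+b(v)\,du,\qquad \tau^{-1}\nabla\tau=\nabla+\Gamma,\quad \Gamma=\Gamma'(v)\nabla v+\Gamma''(v)\,du .$$
Here $a,b,\Gamma',\Gamma''$ are smooth tensorial functions of $v\in TN$ determined by $g$, and $\Gamma$ is $\mathfrak{so}(V)$-valued. The Jacobi equation gives $a,b=I+O(|v|^2)$, and radial parallelism gives $\Gamma'(0)=\Gamma''(0)=0$. Put $S_v(\psi)=\tau^{-1}S(\tau\psi)\tau$.

By **data** we mean a smooth nowhere vanishing null $V_{\mathbb C}$-valued $(1,0)$-form $\Phi$, together with a smooth $\mathfrak g$-valued $(0,1)$-form $B$, such that $\nabla_{\bar w}\Phi=B\Phi$. The **background data** are $(\varphi,S(\varphi))$.

The unknown is a section $x=(v,\xi)$ of $V\oplus\mathfrak g$. We want $\partial\tilde u=\tau\psi$, where $\psi=e^\xi\Phi$. Write $\omega=2\operatorname{Re}\psi$ and $\mathcal D_\xi=(e^{\operatorname{ad}\xi}-1)/\operatorname{ad}\xi$, so that $(\nabla e^\xi)e^{-\xi}=\mathcal D_\xi\nabla\xi$. Define
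$$F^1(x)=a(v)^{-1}\big(\omega-b(v)\,du\big),\qquad \hat\Gamma=\Gamma'(v)F^1(x)+\Gamma''(v)\,du,$$
$$F^2(x)=\mathcal D_\xi^{-1}\big(S_v(\psi)-\hat\Gamma^{0,1}-e^\xi Be^{-\xi}\big).$$
The map $F=(F^1,F^2)$ involves no derivatives of $x$. Choose $r_0$ so that, for $|x|\le r_0$, it is defined and $e^{-\xi}$ has operator norm at most $4/3$.

Introduce the defects
$$\zeta=\nabla v-F^1(x),\qquad \kappa=\nabla^{0,1}\xi-F^2(x),\qquad \eta=a(v)\zeta=\tau^{-1}d\tilde u-\omega .$$
Then $\Gamma=\hat\Gamma+\Gamma'(v)\zeta$, and
$$(\nabla+\hat\Gamma)_{\bar w}\psi-S_v(\psi)\psi=(\mathcal D_\xi\kappa)\psi. \tag{1}$$
Hence **if $x$ is smooth and $\zeta=\kappa=0$, then $\tilde u$ is an $\mathbf H$-immersion with $\partial\tilde u=\tau e^\xi\Phi$.**

The system is overdetermined, but it satisfies an identity. The vector $S_v(\psi)\psi$ is real and $d\bar w\wedge dw$ is imaginary, so (1) gives $d^{\nabla+\hat\Gamma}\omega=2\operatorname{Re}(\mathcal D_\xi\kappa\wedge\psi)$. The Levi-Civita connection is torsion free, so $d^{\nabla+\Gamma}(\eta+\omega)=0$. Therefore
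$$d^\nabla\eta+\Gamma\wedge\eta+(\Gamma'(v)\zeta)\wedge\omega+2\operatorname{Re}(\mathcal D_\xi\kappa\wedge\psi)=0. \tag{2}$$
By approximation, (2) holds in distributions for $x\in W^{1,4}$.

Let $F_0$ denote $F$ for the background data. Then $F_0(0)=0$. Let $F_0'$ be its derivative at $x=0$. The linearized defects are
$$L_1x=\nabla v-2\operatorname{Re}(\xi\varphi),\qquad L_2x=\nabla^{0,1}\xi+(\text{real-linear terms of order zero in }x).$$
Linearizing (2) gives
$$d^\nabla L_1x+2\operatorname{Re}(L_2x\wedge\varphi)=0. \tag{3}$$

## 3. Linear theory

We use standard elliptic theory. In particular, Cauchy–Riemann operators with totally real boundary conditions are Fredholm and satisfy boundary regularity; see [MS, Appendices B and C]. The next lemma is the classical duality argument of Lax and Malgrange.

**Lemma 1.** Let $P$ be a real-linear operator with smooth coefficients on a vector bundle over $M$. Suppose its principal part is $\bar\partial$ or a scalar Laplacian. Then $Pv=f$ is solvable for every $f\in W^{l,4}$, with the full gain of derivatives, and $v$ can be chosen smooth if $f$ is smooth. Smooth solutions of $Pv=0$ take arbitrary values at any two distinct points of $M$.

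*Proof.* Extend $P$ to an operator of the same type on a closed connected surface $\hat M\supset M$, and put $O=\hat M\setminus M$. By Carleman–Aronszajn unique continuation, restriction to $O$ is injective on the finite-dimensional space $\ker P^*$. So any extension of $f$ can be made orthogonal to $\ker P^*$ by adding an element of $C_c^\infty(O)$. This proves solvability.

Suppose a linear functional $\lambda$ of the values at $p$ and $q$ annihilates all smooth solutions on $M$. Then $\lambda=P^*T$ for a distribution $T$ on $\hat M$. This $T$ annihilates every element of $C_c^\infty(O)$ orthogonal to $\ker P^*$. After subtracting an element of $\ker P^*$, we may assume $T=0$ on $O$. By unique continuation, $T$ is supported in $\{p,q\}$. An elliptic operator of positive order raises the order of any nonzero distribution with finite support. Since $\lambda$ has order zero, $T=0$ and $\lambda=0$. ∎

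**Lemma 2.** Let $\alpha\in W^{1,4}$ be a $V$-valued 1-form and $\beta\in L^4$ a $\mathfrak g$-valued $(0,1)$-form, with
$$d^\nabla\alpha+2\operatorname{Re}(\beta\wedge\varphi)=0.$$
Then $L_1x=\alpha$, $L_2x=\beta$ has a solution with $v\in W^{2,4}$ and $\xi\in W^{1,4}$. If $\alpha=\beta=0$, there are smooth solutions with arbitrary values of $v$ at two given distinct points.

*Proof.* For $\langle Y,\varphi\rangle=0$, let $\ell(v,Y)$ be the linearization at $(0,\varphi)$ of
$$(v,\psi)\mapsto(\nabla+\Gamma)_{\bar w}\psi-S_v(\psi)\psi.$$
Since $\Gamma-\hat\Gamma$ vanishes to second order, (1) gives
$$(L_2x)\varphi=\ell(v,\xi\varphi). \tag{4}$$
Put $\mathcal Cv=\langle\nabla_wv,\varphi\rangle$ and $\pi Y=Y-|\varphi|^{-2}\langle Y,\varphi\rangle\bar\varphi$.

The linearization of "mean curvature vector minus $\mathbf H$" vanishes on tangential variations, because these are reparametrizations. It therefore has the form $Jv^\perp$, with $J=\frac12\Delta^\perp+$ lower order terms. We claim that
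$$\ell(v,\pi\nabla_wv)^\perp=|\varphi|^2Jv^\perp+|\varphi|^{-2}\,\overline{\mathcal Cv}\;\mathrm{II}(\partial_w,\partial_w). \tag{5}$$

To see this, let $u_s=\exp_u(sv)$. Choose $Z=\partial_w+\mu\partial_{\bar w}$, with $\mu=\mu(s)$ small, so that $\psi_s=du_s(Z)$ is null. Then $\mu'(0)=-|\varphi|^{-2}\mathcal Cv$, and the variation of $\psi_s$ is $\pi\nabla_wv$. Since $\partial_{\bar w}=\bar Z-\bar\mu\partial_w$, the part of $\nabla_{\bar w}\psi_s-S(\psi_s)\psi_s$ normal to $u_s$ is
$$|\psi_s|^2\big(\vec H_{u_s}-\mathbf H(\psi_s)\big)-\bar\mu\,\mathrm{II}_{u_s}(\partial_w,Z).$$
Differentiating at $s=0$ proves (5).

Now use Lemma 1 to solve the globally defined equation
$$|\varphi|^2Jv^\perp=\operatorname{Re}\Big(\beta\varphi+\ell(0,\pi\alpha_w)-|\varphi|^{-2}\,\overline{\langle\alpha_w,\varphi\rangle}\;\mathrm{II}(\partial_w,\partial_w)\Big)^\perp. \tag{6}$$
For a vector field $X\partial_w$ we have $\mathcal C(2\operatorname{Re}(X\varphi))=|\varphi|^2\overline{X_{\bar w}}$. So Lemma 1 also lets us choose the tangential part of $v$ with $\mathcal Cv=\langle\alpha_w,\varphi\rangle$. We obtain $v\in W^{2,4}$.

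Put $Y=\nabla_wv-\alpha_w$ and $\xi=|\varphi|^{-2}Y\wedge\bar\varphi$. Since $\langle Y,\varphi\rangle=0$, we have $\xi\varphi=Y$, that is, $L_1x=\alpha$.

Consider the vector $(L_2x-\beta)\varphi$. It is real by (3) and the hypothesis. It is orthogonal to $\varphi$ by skew-symmetry, and hence normal. By (4), (5) and (6), it vanishes.

Thus $L_2x-\beta$ takes values in the complex subbundle $\mathfrak g_0=\{\xi:\xi\varphi=0\}$. On sections of $\mathfrak g_0$ we have $L_1(0,\cdot)=0$, and by (4), $L_2(0,\cdot)$ is a Cauchy–Riemann operator on $\mathfrak g_0$. Lemma 1 removes the remaining error.

The last assertion follows by prescribing the values of $v^\perp$ and $X$ in this construction. ∎

### Collars

Near each component of $bM$, fix a holomorphic coordinate $z$ with $|z|\le1$ and with $|z|=1$ on $bM$. Write $w=\log z=t+i\vartheta$. Choose $r\in[\frac12,1)$ close to 1, so that the coordinates are defined slightly beyond the disjoint collars $\{r\le|z|\le1\}$. Let $A$ be the union of these collars, and let $M_0=\overline{M\setminus A}$.

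Fix a conformal metric on $M$ equal to $|dw|^2$ on $A$. Fix a cutoff $0\le\chi\le1$ equal to 1 near $bM$ and to 0 near $M_0$.

Let $\mathcal X$ be the Banach space of triples $(v,y,\xi)$ such that

- $v\in C^0(M,V)$, $v|_{M_0}\in W^{1,4}$ and $\nabla_tv\in C^0(A)$;
- $y\in W_0^{1,4}(M_0,V)$;
- $\xi\in W^{1,4}(M,\mathfrak g)$.

Define $L:\mathcal X\to\mathcal Y=L^4(M_0)\times C^0(A)\times L^4(M)$ by
$$L(v,y,\xi)=\big(L_1x|_{M_0}-*\nabla y,\ \ L_1x(\partial_t)|_A,\ \ L_2x\big).$$
For $f=(\alpha,\beta)$, write $[f]=(\alpha|_{M_0},\alpha(\partial_t)|_A,\beta)$. The equation $L(v,y,\xi)=[f]$ imposes only part of the overdetermined system. Lemma 5 will recover the rest.

**Lemma 3.** The operator $L$ has a bounded right inverse $R$ such that $\operatorname{Im}\xi|_{bM}$ is smooth for every element of its range.

*Proof.* Let $\mathcal X_0\subset\mathcal X$ be defined by $\operatorname{Im}\xi|_{bM}=0$. The terms of order zero in $\xi$ are compact. Without them, $L|_{\mathcal X_0}$ is triangular, with three diagonal blocks:

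- $(v,y)\mapsto\nabla v-*\nabla y$ on $M_0$, which is a Cauchy–Riemann operator on $V_{\mathbb C}$ with real boundary values;
- $\nabla_t$ on $A$ with given initial values, which is invertible;
- $\nabla^{0,1}$ on $\mathfrak g$ with real boundary values.

Hence $L|_{\mathcal X_0}$ is Fredholm.

The elements $[f]$ with $f=(\alpha,\beta)$ smooth are dense in $\mathcal Y$. We show that they lie in $L\mathcal X$. Solve
$$d^\nabla\alpha'=-d^\nabla\alpha-2\operatorname{Re}(\beta\wedge\varphi)$$
on $M_0$ with $\alpha'=*\nabla y$ and $y|_{bM_0}=0$. This is a Dirichlet problem for $\nabla^*\nabla$. Along $bM_0$ we have $\alpha'(\partial_t)=\pm\nabla_\vartheta y=0$. Continue the solution to $A$ by setting $\alpha'(\partial_t)=0$ and integrating in $t$. Then $\alpha'$ is continuous and piecewise smooth. Lemma 2, applied to $(\alpha+\alpha',\beta)$, gives $L(v,y,\xi)=[f]$.

So $L\mathcal X$ is dense and contains a closed subspace of finite codimension. Thus $L$ is onto. Elements with smooth $\xi$ are dense in $\mathcal X$, so adjoining finitely many of them to $\mathcal X_0$ makes $L$ surjective and Fredholm. Take a right inverse on that space. ∎

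### The weighted estimate

Let $k\ge2$ be an integer and let $\gamma=\frac18$. Put
$$m=1-|z|+\tfrac1k\ \text{ on }A,\qquad m=1\ \text{ elsewhere},\qquad W=(km)^{-\gamma}.$$
Then $k^{-\gamma}\le W\le1$. For continuous $f$, put
$$\|f\|=\sup_M\,m|f|/W.$$

**Lemma 4.** There is a linear map $f=(\alpha,\beta)\mapsto(v,y,\xi)\in\mathcal X$, defined for continuous $f$, with $L(v,y,\xi)=[f]$. Writing $R_kf=(v,\xi)$, we have
$$|R_kf|\le(C_0W+Ck^{-\gamma})\|f\|,\qquad |\xi|\le C_0\|\beta\|+Ck^{-\gamma}\|f\|,$$
$$\|v\|_{W^{1,4}(M_0)}\le Ck^{-\gamma}\|f\|.$$
If $\beta$ and $\nabla^{0,1}\xi$ belong to $C^{l,1/2}(M)$, then $\xi\in C^{l+1,1/2}(M)$.

*Proof.* Trivialize $\mathfrak g$ unitarily on each collar, and write $\beta=\beta_0\,d\bar z$. With $r_k=1+1/k$, use the classical weighted Cauchy kernel:
$$T\beta(z)=\frac1\pi\int_{r\le|z'|\le1}\frac{r_k^2-|z'|^2}{(r_k^2-\bar z'z)(z-z')}\,\beta_0(z')\,d^2z'.$$
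The fraction differs from $1/(z-z')$ by $\bar z'/(r_k^2-\bar z'z)$, which is holomorphic in $z$ near the closed unit disc. Hence $\bar\partial T\beta=\beta$. Moreover $T$ maps $C^0$ to $W^{1,4}$ and $C^{l,1/2}$ to $C^{l+1,1/2}$, as the Cauchy transform does.

Since $|r_k^2-\bar z'z|\ge\max(m(z),|z-z'|)$, we have
$$|T\beta(z)|\le C_0k^{-\gamma}\|\beta\|\int\frac{m(z')^{-\gamma}\,d^2z'}{\max(m(z),|z-z'|)\,|z-z'|}.$$
The region $|z-z'|<m(z)/2$ contributes at most $C_0m(z)^{-\gamma}$ to the integral. A region $s\le|z-z'|<2s$ contributes at most $C_0s^{-\gamma}$. Summing over $s=2^im(z)$, $i\ge-1$, gives
$$|T\beta|\le C_0W\|\beta\|.$$

Put $\xi_1=\chi T\beta$. Define $v_1=0$ on $M_0$, and on $A$ solve
$$\nabla_tv_1=\big(\alpha+2\operatorname{Re}(\xi_1\varphi)\big)(\partial_t).$$
Integrating outward gives $\int_{\log r}^t(W/m)\,dt\le C_0W$ and $\int W\,dt\le C_0k^{-\gamma}$. Therefore
$$|v_1|\le(C_0W+Ck^{-\gamma})\|f\|.$$

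Consider the remainder $[f]-L(v_1,0,\xi_1)$. Its first component is $\alpha|_{M_0}$, its second is zero, and its third is pointwise at most $CW\|f\|$. Since $4\gamma<1$, its norm in $\mathcal Y$ is at most $Ck^{-\gamma}\|f\|$. Add $R$ of this remainder to $(v_1,0,\xi_1)$. The estimates follow.

For the last assertion, $\xi_1\in C^{l+1,1/2}$, and $\xi-\xi_1$ has smooth imaginary part on $bM$. Elliptic regularity up to the boundary applies to $\xi-\xi_1$. ∎

### Recovering the full system

**Lemma 5.** Suppose the data $(\Phi,B)$ equal the background data on $M_0$. Let $x_0$ be a smooth solution of $L_1x_0=L_2x_0=0$. Suppose $x=x_0+R_kf$ satisfies $|x|\le r_0$ and
$$f=F(x)-F_0'x. \tag{7}$$
If $\|v\|_{W^{1,4}(M_0)}$ is below a positive threshold, independent of $k$ and of the data, then $x$ is smooth on $M$ and $\zeta=\kappa=0$.

*Proof.* Equation (7) and Lemma 4 give
$$\kappa=0,\qquad \zeta=*\nabla y\ \text{ on }M_0,\qquad \zeta(\partial_t)=0\ \text{ on }A.$$
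On $M_0$, pair (2) with $y$ and integrate by parts. Since $a(v)$ is close to $I$ and $\Gamma',\Gamma''=O(|v|)$, we get
$$\tfrac12\|\nabla y\|_2^2\le C\sup_{M_0}|v|\int_{M_0}(1+|\nabla v|)\,|y|\,|\nabla y|\le C\sup_{M_0}|v|\,(1+\|\nabla v\|_4)\,\|\nabla y\|_2^2 .$$
Here we used $\|y\|_4\le C\|\nabla y\|_2$. For small $v$ this forces $y=0$. So $\zeta=0$ on $M_0$, and $v|_{M_0}$ is $C^1$.

On $A$, the section $v$ solves the ordinary differential equation $\nabla_tv=F^1(v,\xi)(\partial_t)$, with $C^1$ initial values and with $\xi\in W^{1,4}$. Gronwall's inequality, applied to difference quotients in $\vartheta$, gives $v\in W^{1,4}(M)$. Thus (2) holds across $bM_0$.

Since $\eta(\partial_t)=0$, identity (2) on the collar reads
$$\nabla_t\big(\eta(\partial_\vartheta)\big)+\Gamma(\partial_t)\,\eta(\partial_\vartheta)-\big(\Gamma'(v)\,a(v)^{-1}\eta(\partial_\vartheta)\big)\,\omega(\partial_t)=0.$$
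On almost every radial line this is a homogeneous linear equation with bounded coefficients. Its solution vanishes in $M_0$. Hence $\eta=0$ and $\zeta=0$ on $M$.

Finally, $x\in W^{1,4}\subset C^{0,1/2}$. If $x\in C^{l,1/2}$, then $f$, $\nabla v$ and $\nabla^{0,1}\xi$ are also in $C^{l,1/2}$. Lemma 4 gives $x\in C^{l+1,1/2}$. So $x$ is smooth. ∎

Put $Q(x)=F_0(x)-F_0'x$. Then $Q(0)=0$ and
$$|Q(x)-Q(x')|\le C(|x|+|x'|)\,|x-x'|. \tag{8}$$

Let $\Sigma=M$ if $n\ge5$, and $\Sigma=bM$ otherwise. In both cases $2\dim\Sigma<n$.

**Lemma 6.** The map $u$ is a $C^1(M)$-limit of $\mathbf H$-immersions that are injective on $\Sigma$.

*Proof.* Since $u$ is an immersion, the set $\mathcal P$ of pairs $p\ne q$ in $\Sigma$ with $u(p)=u(q)$ is compact. All such pairs for a $C^1$-close map lie near $\mathcal P$.

By Lemma 2 and compactness, there is a finite-dimensional space $\mathcal Z$ of smooth solutions $x_0=(v_0,\xi_0)$ of the linearized system such that $x_0\mapsto v_0(p)-v_0(q)$ is onto for every $(p,q)\in\mathcal P$.

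For small $x_0\in\mathcal Z$, the implicit function theorem solves $f=Q(x_0+R_2f)$ in $C^0$, with $f=O(|x_0|^2)$. Lemma 5 gives $\mathbf H$-immersions $u_{x_0}$. Because $\nabla v=F_0^1(x)$, this family is jointly $C^1$ in $(x_0,p)$. Its derivative in the parameter at $0$ is $x_0\mapsto v_0$.

By transversality, near $x_0=0$ the set
$$\{(x_0,p,q):\ p\neq q\text{ in }\Sigma,\ u_{x_0}(p)=u_{x_0}(q)\}$$
is a finite union of $C^1$ manifolds of dimension at most $\dim\mathcal Z+2\dim\Sigma-n<\dim\mathcal Z$. Its projection to $\mathcal Z$ has measure zero. Choose a small $x_0$ outside this projection. ∎

## 4. Inserting an Enneper layer

Near $bM$, regard $\varphi$ as the vector $u_w$, where $w=\log z$. Call a smooth null section $\theta$ of $V_{\mathbb C}|_{bM}$ **admissible** if $\langle\varphi,\theta\rangle$ has no zeros and there is a smooth section $\nu$ with
$$\langle\nu,\varphi\rangle=\langle\nu,\theta\rangle=0,\qquad\langle\nu,\nu\rangle=-2\langle\varphi,\theta\rangle. \tag{9}$$

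**Lemma 7.** Every smooth nowhere vanishing null section $\theta$ over $bM$ can be uniformly approximated by null sections $\theta'$ with $|\theta'|=|\theta|$ such that, on each boundary circle, either $\theta'$ or $z\theta'$ is admissible.

*Proof.* In the projective null quadric, the equation $\langle\varphi,\cdot\rangle=0$ defines a complex hypersurface. It has real codimension two, so a generic section over a circle avoids it.

The span of $\varphi$ and $\theta'$ is then nondegenerate, and (9) defines a bundle of affine quadrics in its orthogonal complement. For $n\ge4$ the fibres are connected, so the bundle has a section over the circle. For $n=3$ it is a double cover, and multiplying $\theta'$ by $z$ changes its monodromy. ∎

Fix $p_0\in M^\circ$. Let $\operatorname{rad}(u)$ be the distance from $p_0$ to $bM$ in the metric $u^*g$.

In the next statement, $\theta$ is extended smoothly to a section supported in the collars. The choice of extension affects $z^{2k}\theta$ only by $O(1/k)$.

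**Proposition 8.** There are $\varepsilon_0$ and $C_0$, depending only on $(N,g,\mathbf H,K)$, with the following property. Let $u:M\to K$ be an $\mathbf H$-immersion, let $\theta$ be admissible with $|\theta|\le\sqrt2$, and let $0<\varepsilon\le\varepsilon_0$. Then for all large $k$ there are $\mathbf H$-immersions $u_k=\exp_uv_k$ of $M$ such that:

**(a)** $u_k\to u$ in $C^1$ on compact subsets of $M^\circ$.

**(b)** $\sup_M|v_k-\varepsilon\operatorname{Re}(z^{2k}\theta)|\le C_0\varepsilon^2$. If $\mathbf H=0$, the bound is $C_0\varepsilon^3$.

**(c)** If $|\theta|=\sqrt2$ on $bM$, then $\operatorname{rad}(u_k)\ge\operatorname{rad}(u)+\varepsilon/2$.

*Proof.* Throughout, $o(1)$ refers to $k\to\infty$ with $u,\theta,\varepsilon$ fixed.

**Step 1: the data.** Choose $A$ so thin that $\theta$ and $\nu$ extend to $A$ with $\theta$ null, $\langle\varphi,\theta\rangle\ne0$, and (9) valid. We keep $|\theta|\le\sqrt2$, with equality in case (c). Put
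$$h=\chi\sqrt{\varepsilon k}\,z^k,\qquad \Phi=(\varphi+h\nu+h^2\theta)\,dw\quad\text{on }A,$$
and $\Phi=\varphi$ on $M_0$. By (9), $\Phi$ is null. For constant vectors in $\mathbb C^3$, the expression $\varphi+h\nu+h^2\theta$ is the Weierstrass expression with Gauss map $h$, as for Enneper's surface.

Let $\sigma=\sqrt k\,|z|^k$ on $A$, and $\sigma=0$ elsewhere. Then
$$|\Phi-\varphi|\le\sqrt2\,\varepsilon\sigma^2+C\sigma.$$
The vectors $\varphi,\nu,\theta$ are linearly independent, so $|\Phi|\ge(1+|h|)/C$.

The vector $X=\nabla_{\bar w}\Phi-S(\varphi)\Phi$ satisfies $\langle X,\Phi\rangle=0$. Since $z^k$ is holomorphic, it also satisfies $|X|\le C\sigma(1+|h|)$. Set
$$B=S(\varphi)+|\Phi|^{-2}X\wedge\bar\Phi.$$
Then $(\Phi,B)$ are data, they equal the background data on $M_0$, and $|B-S(\varphi)|\le C\sigma$.

**Step 2: the fixed point.** Let $G=F-F_0$. The terms of $F$ containing $\Phi$ depend only on $(u(p),x,\Phi)$, through the ambient geometry. They are smooth for $\Phi\ne0$ and positively homogeneous of degree one in $\Phi$. Hence they and their $x$-derivatives are $C_0$-Lipschitz in $\Phi$. The term containing $B$ is linear in $B$. Thus, for $|x|\le r_0$,
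$$|G|+|D_xG|\le C_0\varepsilon\sigma^2+C\sigma. \tag{10}$$

Put $s=k(1-|z|)$. On $A$ we have $km=1+s$ and $|z|^k\le e^{-s}$. Consequently
$$\frac{m\sigma^2}W\le(1+s)^{1+\gamma}e^{-2s}\le1,\qquad\frac{m\sigma}W\le Ck^{-1/2}. \tag{11}$$
On all of $M$ we also have $mW\le k^{-\gamma}$.

For large $k$, Lemma 4 gives both $\sup|R_kf|\le C_0\|f\|$ and $|R_kf|\le CW\|f\|$. On the ball $\|f\|\le r_0/C_0$, consider
$$\Psi(f)=G(R_kf)+Q(R_kf).$$
Estimate the first term using the first of these bounds, together with (10) and (11). Estimate the second term using the second bound, together with (8) and $mW\le k^{-\gamma}$. This gives
$$\|\Psi(f)\|\le C_0\varepsilon+o(1),\qquad\|\Psi(f)-\Psi(f')\|\le(C_0\varepsilon+o(1))\|f-f'\|.$$
All constants depending on $u$ or $\theta$ are contained in the $o(1)$ terms. So there is an $\varepsilon_0$, independent of $u$ and $\theta$, for which $\Psi$ is a contraction of the ball when $\varepsilon\le\varepsilon_0$ and $k$ is large.

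Its fixed point $f=(\alpha,\beta)$ solves (7), and $x=R_kf$ satisfies
$$\sup|x|\le C_0\varepsilon,\qquad|x|\le CW,\qquad\|v\|_{W^{1,4}(M_0)}=o(1).$$
By Lemma 5, $u_k=\exp_uv$ is an $\mathbf H$-immersion with $\partial u_k=\tau e^\xi\Phi$. On compact subsets of $M^\circ$ we have $W\to0$ and $\Phi\to\varphi$. This proves (a).

**Step 3: the displacement.** On $A$ we have $\nabla_tv=F^1(x)(\partial_t)$. Since $a,b=I+O(|v|^2)$,
$$\big|\nabla_t\big(v-\varepsilon\operatorname{Re}(\chi^2z^{2k}\theta)\big)\big|\le C_0(|\xi|+|v|^2)\,\varepsilon\sigma^2+C(\sigma+|x|).$$
We have $\int\sigma^2dt\le\frac12$ and $\int(\sigma+W)\,dt=o(1)$, and $v=o(1)$ on $M_0$. Hence
$$\sup_M|v-\varepsilon\operatorname{Re}(\chi^2z^{2k}\theta)|\le C_0\varepsilon\sup(|\xi|+|v|^2)+o(1). \tag{12}$$
This proves the first bound in (b).

If $\mathbf H=0$, then $F^2$ depends on $\Phi$ only through $\Gamma'(v)F^1$. So the second component of $G$ is at most $C_0|v|\varepsilon\sigma^2+C\sigma$. It follows that $\|\beta\|\le C_0\varepsilon^2+o(1)$, and Lemma 4 gives $\sup|\xi|\le C_0\varepsilon^2+o(1)$. Now (12) gives the second bound.

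**Step 4: the intrinsic distance.** Suppose $|\theta|=\sqrt2$. Fix a small $\delta>0$ such that $\chi=1$ on $\{t\ge-\delta\}$ and $p_0$ lies outside this set. There the length element of $u_k$ is
$$\sqrt2\,|e^\xi\Phi|\,|dw|\ \ge\ \big(\tfrac32\varepsilon\sigma^2-C(1+\sigma)\big)|dw|.$$
So any path crossing from $t=-\delta$ to $t=0$ has length at least $\frac34\varepsilon-C\delta-o(1)$.

By (a), a path from $p_0$ has length at least $\operatorname{rad}(u)-C\delta-o(1)$ before it first reaches $t=-\delta$. Letting $k\to\infty$ and then $\delta\to0$ gives
$$\liminf_k\operatorname{rad}(u_k)\ge\operatorname{rad}(u)+\tfrac34\varepsilon.$$
This proves (c). ∎

## 5. Proofs of the main results

**Lemma 9.** Let $u:M\to N$ be an $\mathbf H$-immersion, let $D\subset M^\circ$ be compact, and let $\delta,\Lambda>0$. There is an $\mathbf H$-immersion $u'$ of $M$, arbitrarily $C^1$-close to $u$ on $D$, with
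$$\sup_M\operatorname{dist}(u',u)<\delta,\qquad\operatorname{rad}(u')>\Lambda.$$

*Proof.* Decrease $\delta$ so that the closed $2\delta$-neighbourhood $K$ of $u(M)$ is compact and $2\delta$ is less than the injectivity radius on $K$. Fix a small $\varepsilon\le\varepsilon_0$ with $\varepsilon<\delta/8$.

We apply Proposition 8 a total of $\lceil2\Lambda/\varepsilon\rceil$ times, obtaining $u^0=u,u^1,u^2,\dots$. Put $d_j(p)=\operatorname{dist}(u^j(p),u(p))$. On each boundary circle, let $q$ be the point $z=1$. We maintain
$$d_j(q)\le2\varepsilon,\qquad\sup_Md_j^2\le(3\delta/4)^2+jC_0\varepsilon^2. \tag{13}$$
For small $\varepsilon$, the last bound stays below $\delta^2$ throughout. So every $u^j$ maps into $K$, and the same $\varepsilon_0$ and $C_0$ work at every step.

Suppose $u^j$ is given. Where $d_j>0$, let $e(p)$ be the unit vector at $u^j(p)$ pointing towards $u(p)$. On each boundary circle, the set $\{d_j\ge\delta/4\}$ lies in a closed arc that omits $q$. Extend $e$ from this set to a unit field on the arc. Over the arc, choose an orthonormal pair $e_1,e_2$ perpendicular to that field.

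The manifold of orthonormal pairs in $\mathbb R^n$ is connected. So we can extend the pair around the circle, with $e_1(q)=e(q)$ if $d_j(q)>0$. Apply Lemma 7 to $e_1-ie_2$, with error less than $\varepsilon^2$. We obtain an admissible $\theta$ with $|\theta|=\sqrt2$ such that
$$|\langle e,\theta\rangle|\le\varepsilon^2\ \text{ on }bM\cap\{d_j\ge\delta/4\},\qquad|\operatorname{Re}\theta(q)-e_1(q)|\le\varepsilon^2.$$

Let $u^{j+1}$ be given by Proposition 8, with $k$ large. Part (b) has three consequences.

- At $q$, we have $d_{j+1}(q)\le|d_j(q)-\varepsilon|+C_0\varepsilon^2\le2\varepsilon$.
- Where $d_j\le\delta/2$, we have $d_{j+1}\le\delta/2+2\varepsilon\le3\delta/4$.
- Where $d_j\ge\delta/2$, we have $|\langle e,v_k\rangle|\le C_0\varepsilon^2$. Near $bM$ this follows by continuity, and away from $bM$ it follows from $z^{2k}\theta\to0$. Taylor's formula for the squared distance then gives $d_{j+1}^2\le d_j^2+C_0\varepsilon^2$.

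So (13) persists. By (c), each step adds at least $\varepsilon/2$ to $\operatorname{rad}$. By (a), each step changes the map on $D$ as little as we wish. ∎

### Proof of Theorem A

Start with the given map $u_0$, a closed disc $D_0\subset M^\circ$ around $p_0$, and any $\delta_0>0$. Using Lemmas 9 and 6, choose inductively $\mathbf H$-immersions $u_j$, increasing compact domains $D_j$ exhausting $M^\circ$, and numbers $0<\delta_j\le\delta_{j-1}/2$, as follows.

1. The map $u_j$ is within $\delta_{j-1}/2$ of $u_{j-1}$ in $C^0(M)$ and in $C^1(D_{j-1})$.
2. The map $u_j$ is injective on $\Sigma$, and the intrinsic distance from $p_0$ to $bD_j$ exceeds $j$.
3. Every map within $\delta_j$ of $u_j$ in $C^0(M)$ and $C^1(D_j)$ is an immersion on $D_j$, satisfies the same distance inequality, and separates all pairs of points of $\Sigma$ at distance at least $1/j$ in a fixed metric on $M$.

The sequence converges uniformly on $M$, and in $C^1$ on compact subsets of $M^\circ$. Its limit $\tilde u$ is within $\delta_j$ of $u_j$ for every $j$. By condition 3, $\tilde u$ is injective on $\Sigma$ and is a complete immersion on $M^\circ$.

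It is conformal and solves $\nabla_{\bar w}\tilde u_w=|\tilde u_w|^2\mathbf H(\tilde u_w)$ weakly. Since it is $C^1$ on $M^\circ$, elliptic regularity shows that it is smooth there. ∎

### Proof of Corollary B

By Theorem A, it suffices to find one $\mathbf H$-immersion $M\to U$.

Choose compact bordered surfaces $M\Subset M''\Subset M'$. Every open Riemann surface admits a holomorphic immersion into $\mathbb C$ [GN], so there is one, $Z:M'\to\mathbb C$.

Take normal coordinates at a point of $U$ and magnify by $1/s$. The rescaled metrics and mean curvature fields depend smoothly on $s$. At $s=0$ they are the Euclidean metric and zero.

We seek a map $(Z,Y_s):M'\to\mathbb C\times\mathbb R^{n-2}$ with the rescaled prescribed mean curvature and with $Y_s|_{bM'}=0$. Near $(s,Y)=(0,0)$, normal spaces project isomorphically to $\mathbb R^{n-2}$. So it suffices to impose the last $n-2$ components of the equation. Their linearization in $Y$ is $\frac12\Delta$, with Dirichlet conditions. The implicit function theorem and elliptic estimates give smooth solutions with $Y_s\to0$ in $C^\infty$.

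The induced complex structures $J_s$ on $M'$ converge smoothly to the given structure $J_0$. The equation for a holomorphic map $(M'',J_0)\to(M',J_s)$ has linearization $\bar\partial$ at the inclusion. This operator has a bounded right inverse in Hölder spaces. The implicit function theorem therefore gives holomorphic immersions close to the inclusion, smooth in the interior of $M''$.

Compose the two maps, restrict to $M$, and scale back. For small $s>0$ the result is an $\mathbf H$-immersion into $U$. ∎

### Proof of Theorem C

The function $\rho$ is a proper Morse function on a connected manifold, and all its critical points are minima. So it has exactly one critical point, and $N$ is diffeomorphic to $\mathbb R^n$. Normalize $\min\rho=0$.

**Claim.** Let $0\le s<s'<c$, and let $D\subset M^\circ$ be a compact domain. Let $u$ be a conformal minimal immersion of $M$ with $\rho\circ u>s$ on $M\setminus D^\circ$. Then there is a conformal minimal immersion $u'$, arbitrarily $C^1$-close to $u$ on $D$, with $\rho\circ u'>s$ on $M\setminus D^\circ$ and $\rho\circ u'>s'$ on $bM$.

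To prove this, choose
$$\max(s',\max\rho\circ u)<s_1<s_2<s_3<c,\qquad K=\{\rho\le s_3\}.$$
We iterate Proposition 8 with a fixed small $\varepsilon$.

Along the boundary of the current surface $u^j$, the bundle $\ker d\rho$ is orientable of rank $n-1\ge2$, and hence trivial. Choose an orthonormal pair $e_1,e_2$ in it. Choose a smooth function $\lambda:bM\to[\varepsilon,1]$ equal to 1 on $\{\rho\circ u^j\le s_1\}$ and to $\varepsilon$ near $\{\rho\circ u^j\ge s_2\}$. Obtain an admissible $\theta$ from $\lambda(e_1-ie_2)$ by Lemma 7, with error less than $\varepsilon^2$.

For large $k$, the cubic bound in Proposition 8(b) and Taylor's formula give, on all of $M$,
$$\Big|\rho\circ u^{j+1}-\rho\circ u^j-\tfrac{\varepsilon^2}2\operatorname{Hess}\rho\big(\operatorname{Re}(z^{2k}\theta),\operatorname{Re}(z^{2k}\theta)\big)\Big|\le C_0\varepsilon^3.$$
Thus there is $c_0>0$, depending only on the ambient data, such that in one step the value of $\rho\circ u^j$:

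- decreases by at most $C_0\varepsilon^3$, and increases by at most $C_0\varepsilon^2$, at every point;
- increases by at most $C_0\varepsilon^3$ where it is at least $s_2$;
- increases by at least $c_0\varepsilon^2$ at boundary points where it is at most $s_1$.

Here $C_0$ may also depend on $\rho$.

Perform $\lceil s_2/(c_0\varepsilon^2)\rceil$ steps. The cubic errors sum to $O(\varepsilon)$. For small $\varepsilon$, all the surfaces satisfy $\rho\le s_2+O(\varepsilon)<s_3$, and they retain $\rho>s$ on $M\setminus D^\circ$. So the iteration can be carried out.

Each boundary point exceeds the level $s_1$ at some step, and therefore ends above $s_1-O(\varepsilon)>s'$. Closeness on $D$ follows from Proposition 8(a). This proves the claim.

Now choose $0=c^{(0)}<c^{(1)}<\cdots\to c$. Start with a conformal minimal immersion $u_0$ of $M$ that omits the minimum point of $\rho$, as constructed in the proof of Corollary B.

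Repeat the induction used for Theorem A, requiring closeness only in $C^1(D_{j-1})$. At each stage apply the Claim, then Lemma 9, then Lemma 6. The last two can be applied with uniform error small enough to preserve the strict inequalities from the Claim. Taking $D_j$ large enough, we obtain condition 2 and also
$$\rho\circ u_j>c^{(j-1)}\ \text{ on }M\setminus D_{j-1}^\circ,\qquad\rho\circ u_j>c^{(j)}\ \text{ on }M\setminus D_j^\circ.$$

Choose $\delta_j$ so small that every map within $\delta_j$ of $u_j$ in $C^1(D_j)$ has the following properties. It is an immersion on $D_j$, satisfies the intrinsic distance bound, and has $\rho>c^{(j-1)}$ on $D_j\setminus D_{j-1}^\circ$. If $n\ge5$, it is also injective on $D_j$.

The limit is a complete conformal minimal immersion $M^\circ\to N$ along which $\rho$ tends to $c$ at infinity. Hence it is proper. If $n\ge5$ it is also injective, and so it is an embedding. ∎
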